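# C\*-simplicity is algebraic, and simplicity of reduced $L^p$ algebras does not depend on $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a discrete group $G$ is C\*-simple if and only if $\mathbb ZG$ acts faithfully on $\mathbb Z[G/H]$ for every amenable subgroup $H$. For $1<p<\infty$, this is also equivalent to simplicity of the reduced $L^p$ operator algebra of $G$, which gives the converse to a theorem of Phillips. More generally, for every Hausdorff étale groupoid, simplicity and the ideal intersection property of the reduced $L^p$ algebra are independent of $p\in(1,\infty)$, and their failure is witnessed by a single compactly supported function. We determine exactly which symmetric sequence spaces give simple group algebras. Finally, we construct a non-Hausdorff ample groupoid whose Steinberg algebra is simple over every field but whose reduced C\*-algebra is not simple.

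## 1. Introduction

### Previous results

A discrete group $G$ is *C\*-simple* if $C^*_r(G)$ is simple. Kalantar and Kennedy [KK] showed that this is equivalent to the existence of a topologically free boundary action. It is also equivalent to each of the following:

- weak equivalence of $\lambda_{G/H}$ and $\lambda_G$ for all amenable $H\le G$ [BKKO];
- Powers' averaging property [Ha, Ke];
- the absence of amenable confined subgroups [Ke].

Let $F^p_r(G)$ be the closure of $\mathbb CG$ in $B(\ell^p(G))$. Extending work of Hejazian and Pooya [HP] on Powers groups, Phillips [Ph] proved that C\*-simplicity implies simplicity of $F^p_r(G)$ for $1<p<\infty$. He proved the same for the involutive version $B^{p,*}_r(G)$, and for the analogous algebras on reflexive Orlicz spaces and certain Lorentz spaces. He left open the converse implications and the nonreflexive Orlicz case.

For crossed products and étale groupoids, the case $p=2$ is treated in [Ka, Bor, KKLRU], and most recently in [BK, Bol]. For $p\ne2$, Bardadyn, Kwaśniewski and McKee [BKM] proved simplicity for minimal topologically free Hausdorff groupoids. That condition is not necessary: no nontrivial group satisfies it.

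The obstacle to a converse is the following. To prove that a C\*-algebra is not simple, it suffices to find a nonzero representation that is not isometric. For a Banach algebra one must find an element of the kernel. We show that there is such an element in the integral group ring.

### New results

**Theorem A.** *For a discrete group $G$, the following are equivalent.*

1. *$C^*_r(G)$ is simple.*
2. *$F^p_r(G)$ is simple for some, equivalently every, $p\in(1,\infty)$.*
3. *$B^{p,*}_r(G)$ is simple for some, equivalently every, $p\in(1,\infty)$.*
4. *No proper ideal of $C^*_r(G)$ contains a nonzero element of $\mathbb ZG$.*
5. *For some, equivalently every, nonzero commutative unital ring $R$, the $RG$-module $R[G/H]$ is faithful for all amenable subgroups $H\le G$.*

By [BKKO], $C^*_r(G)$ has a unique tracial state exactly when the *group* acts faithfully on $G/H$ for every amenable $H$. Theorem A says that $C^*_r(G)$ is simple exactly when the *group ring* acts faithfully on the corresponding permutation modules.

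In Section 2 we attach a Banach algebra $F^{\mathcal E}_r(\mathcal G)$ to a groupoid $\mathcal G$ and a finite set $\mathcal E$ of symmetric sequence norms. The choice $\mathcal E=\{\ell^p\}$ gives $F^p_r(\mathcal G)$, and $\mathcal E=\{\ell^2\}$ gives $C^*_r(\mathcal G)$. Call $\mathcal E$ *admissible* if all its members have nontrivial Boyd indices, as $\ell^p$ does for $1<p<\infty$.

**Theorem B.** *Let $\mathcal G$ be a locally compact Hausdorff étale groupoid with nonempty unit space $X$. Exactly one of the following holds.*

- *(a) For every admissible $\mathcal E$, every nonzero closed ideal of $F^{\mathcal E}_r(\mathcal G)$ has nonzero intersection with $C_0(X)$.*
- *(b) There is a nonzero $f\in C_c(\mathcal G)$ such that, for every $\mathcal E$, the closed ideal of $F^{\mathcal E}_r(\mathcal G)$ generated by $f$ has zero intersection with $C_0(X)$.*

*For admissible $\mathcal E$, the algebra $F^{\mathcal E}_r(\mathcal G)$ is simple if and only if $C^*_r(\mathcal G)$ is simple. In particular, simplicity of $F^p_r(\mathcal G)$ is independent of $p\in(1,\infty)$.*

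No countability, compactness or transitivity is assumed. The theorem covers all reduced $L^p$ crossed products of commutative C\*-algebras by discrete groups. The compactly supported witness in (b) is new even for $p=2$.

**Theorem C.** *Let $G$ be an infinite group and $E$ any symmetric sequence norm.*

1. *$F^E_r(G)$ is simple if and only if $E$ has nontrivial Boyd indices and $G$ is C\*-simple.*
2. *$F^E_r(G)$ has a unique bounded unital trace if and only if $E$ has nontrivial Boyd indices and $G$ has no nontrivial amenable normal subgroup.*

An Orlicz sequence space has nontrivial Boyd indices exactly when it is reflexive [Boy, LT]. So Question 4.13 of [Ph] has a positive answer: on a nonreflexive Orlicz space, the algebra of a nontrivial group is never simple. (For finite groups this is obvious.)

The last theorem shows that compactly supported witnesses need not exist without the Hausdorff hypothesis.

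**Theorem D.** *There is a second countable, minimal, effective, ample groupoid with compact Hausdorff unit space whose Steinberg algebra is simple over every field and whose reduced C\*-algebra is not simple. Its singular ideal $J$ is nonzero, but $J\cap\mathscr C_c(\mathcal G)=0$.*

The question whether simplicity of the complex Steinberg algebra implies simplicity of the reduced C\*-algebra arises from [CEPSS]. Positive answers for several classes appear in [GNSV, BGHL, Hu1, AS]; see also [MS, Hu2] for related work on $J$. Theorem D answers it negatively. It also answers [Hu1, Question 1.1], which asks whether $J\cap\mathscr C_c(\mathcal G)=0$ implies $J=0$.

The proofs use only standard functional analysis. In particular, we assume none of the characterizations of C\*-simplicity quoted above. The main new step is in Section 4.

## 2. The algebras

### Symmetric norms

A *symmetric norm* $E$ is a norm on the finitely supported complex sequences that is invariant under permutations and under multiplication by unimodular sequences. By convexity, $|\xi|\le|\eta|$ implies $\|\xi\|\le\|\eta\|$. The norm makes sense for finitely supported functions on any set $I$, and we write $E(I)$ for the completion.

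Let $D_k\xi$ be the function $(i,j)\mapsto\xi(i)$ on $I\times\{1,\dots,k\}$. Put
$$
d_k^-=\inf_{\xi\ne0}\frac{\|D_k\xi\|}{\|\xi\|},\qquad
d_k^+=\sup_{\xi\ne0}\frac{\|D_k\xi\|}{\|\xi\|},\qquad
\theta_k(E)=\frac1{d_k^-}+\frac{d_k^+}{k},
$$
where $\xi$ ranges over finitely supported sequences. Then $1\le d_k^-\le d_k^+\le k$. Both sequences are nondecreasing, $d_k^-$ is supermultiplicative, and $d_k^+$ is submultiplicative.

The *Boyd indices* are $p_E=\lim\log k/\log d_k^+$ and $q_E=\lim\log k/\log d_k^-$. They are *nontrivial* if $p_E>1$ and $q_E<\infty$. In that case $\theta_k(E)\to0$. Otherwise, either $d_k^-=1$ for all $k$, or $d_k^+=k$ for all $k$. For $\ell^p$ we have $d_k^\pm=k^{1/p}$.

Row and column sums of a matrix always mean sums of absolute values.

**Lemma 2.1.** *Let $T$ be a matrix with finitely supported columns, all of whose row and column sums are at most $1$. For every symmetric norm:*

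1. *$\|T\|\le1$.*
2. *If the column sums are at most $1/k$, then $\|T\|\le1/d_k^-$. If the row sums are at most $1/k$, then $\|T\|\le d_k^+/k$.*

*Moreover, every bounded operator $S$ on $E(I)$ and every finite $F\subseteq I$ satisfy*
$$\Big|\sum_{i,j\in F}S_{ij}\Big|\le|F|\,\|S\|.\tag{2.1}$$

*Proof.* For (1), we may assume that $T$ is finite, square and nonnegative. It is then dominated entrywise by a doubly stochastic matrix, which is a convex combination of permutation matrices.

For (2), in the first case apply (1) to $D_kT$ to get $d_k^-\|T\xi\|\le\|\xi\|$. In the second case apply (1) to $TD_k^t$, and use $(TD_k^t)D_k=kT$.

For (2.1), the matrix $A$ with entries $1/|F|$ on $F\times F$ and zero elsewhere is a contraction by (1), and $AS1_F=|F|^{-1}\big(\sum_{i,j\in F}S_{ij}\big)1_F$. ∎

### Groupoids

Until Section 7, $\mathcal G$ is as in Theorem B, with source and range maps $s,r$. Write $\mathcal G_x=s^{-1}(x)$. All bisections are open. If $B$ is a bisection and $z\in s(B)$, then $Bz$ denotes the arrow in $B$ with source $z$. If $r(\beta)\in s(B)$, we write $B\beta$ for $(B\,r(\beta))\beta$.

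The convolution algebra $C_c(\mathcal G)$ acts on finitely supported functions on $\mathcal G_x$ by
$$\lambda_x(f)\delta_\beta=\sum_{\gamma\in\mathcal G_{r(\beta)}}f(\gamma)\delta_{\gamma\beta}.$$
Each $f$ is a finite sum of functions compactly supported in bisections. Hence the row and column sums of $\lambda_x(f)$ are bounded by a constant $R_f$ independent of $x$.

For a nonempty finite set $\mathcal E$ of symmetric norms, let $F^{\mathcal E}_r(\mathcal G)$ be the completion of $C_c(\mathcal G)$ in the norm
$$\|f\|_{\mathcal E}=\max_{E\in\mathcal E}\ \sup_{x\in X}\|\lambda_x(f)\|_{B(E(\mathcal G_x))}.$$
This includes the algebras of [Ph] mentioned above. In particular, $B^{p,*}_r(G)$ corresponds to $\mathcal E=\{\ell^p,\ell^q\}$, where $1/p+1/q=1$.

We have $\|f\|_\infty\le\|f\|_{\mathcal E}$, with equality if $f$ is supported in a bisection. So $C_0(X)$ is a closed subalgebra, and every $a\in F^{\mathcal E}_r(\mathcal G)$ defines a function in $C_0(\mathcal G)$. This function determines $a$, because $\lambda_x(a)$ has entries $a(\alpha\beta^{-1})$.

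A Banach algebra is *simple* if it has no nonzero proper closed ideal.

## 3. A boundary

We adapt the Furstenberg–Glasner construction of boundaries [Gl]. For groupoids with compact unit space, compare [Bor, KKLRU].

Let $\mathfrak M$ be the compact convex set of *means* on $\mathcal G$, that is, finitely additive probability measures on all subsets of $\mathcal G$. Put
$$M=\{(x,m)\in X\times\mathfrak M:\ m(r^{-1}(V))=1\text{ for every open }V\ni x\}.$$
This set is closed. Its fibre over $x$ is compact and convex, and contains $(x,\delta_x)$.

For $\gamma\in\mathcal G_x$, choose a bisection $B\ni\gamma$ and set $\gamma(x,m)=(r(\gamma),B_*m)$. Here $B_*m$ is the image of $m$ under $\beta\mapsto B\beta$. Two bisections through $\gamma$ agree over a neighbourhood of $x$, so this defines an action of $\mathcal G$ on $M$. Each bisection $B$ acts as a fibrewise affine homeomorphism $y\mapsto By$ between the parts of $M$ over $s(B)$ and $r(B)$.

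By Zorn's lemma, there is a minimal closed invariant set $Q\subseteq M$ among those whose fibres $Q_x$ are all nonempty and convex. Fix such a $Q$, and let
$$Y=\overline{\bigcup_{x\in X}\operatorname{ext}Q_x}.$$
Then $Y$ is invariant, and the projection $\pi:Y\to X$ is proper and surjective. Write $Y_x=\pi^{-1}(x)$. Properness gives:

**(P)** *An open subset of $Y$ containing $Y_x$ contains $\pi^{-1}(W)$ for some open $W\ni x$.*

The first lemma expresses strong proximality.

**Lemma 3.1.** *Let $V\subseteq X$ be open, let $U\subseteq\pi^{-1}(V)$ be nonempty and open, and let $0<\varepsilon<1$. There are a nonempty open $W\subseteq X$ and bisections $B_1,\dots,B_n$, not necessarily distinct, with $s(B_i)=W$ and $r(B_i)\subseteq V$, such that*
$$\#\{i:B_iy\notin U\}<\varepsilon n\qquad\text{for every }y\in\pi^{-1}(W).$$

*Proof.* For $\gamma\in\mathcal G_x$, write $\gamma^{-1}U=\{y\in Y_x:\gamma y\in U\}$. All measures below are Radon. We first claim that some $x\in X$ satisfies
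$$\sup_{\gamma\in\mathcal G_x}\nu(\gamma^{-1}U)>1-\varepsilon\quad\text{for every }\nu\in\operatorname{Prob}(Y_x).\tag{3.1}$$

Let $P$ be the set of pairs $(x,\nu)\in X\times\operatorname{Prob}(\mathfrak M)$ such that $\delta_x\otimes\nu$ is carried by $Y$ and gives mass at most $1-\varepsilon$ to $B^{-1}U$ for every bisection $B$. The mass of an open subset of $X\times\mathfrak M$ is a lower semicontinuous function of $(x,\nu)$, so $P$ is closed. It is invariant under pushing forward by arrows, and its fibres are convex.

If the claim fails, every fibre of $P$ is nonempty. The barycentre map $X\times\operatorname{Prob}(\mathfrak M)\to X\times\mathfrak M$ is continuous and proper, and it is equivariant on $P$. So the image of $P$ is a closed invariant subset of $Q$ with nonempty convex fibres. By minimality it equals $Q$.

Now $U$ contains an extreme point $y$ of some $Q_x$. The only probability measure on $Q_x$ with barycentre $y$ is $\delta_y$. Hence $\delta_y$ belongs to $P$, although it gives $U$ mass $1$. This contradiction proves the claim.

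Fix $x$ as in (3.1). Let $\mathcal D$ be the convex set of functions in $C(Y_x,\mathbb R)$ dominated by a finite convex combination of the functions $1_{\gamma^{-1}U}$. Suppose that $\mathcal D$ misses the open convex set $\{\varphi:\varphi>1-\varepsilon\}$. A separating functional is then positive, so we obtain $\nu\in\operatorname{Prob}(Y_x)$ with $\nu(\varphi)\le1-\varepsilon$ for all $\varphi\in\mathcal D$. By regularity, this contradicts (3.1).

Thus some convex combination of the $1_{\gamma^{-1}U}$ exceeds $1-\varepsilon$ everywhere on $Y_x$. It takes finitely many values, so we may make its coefficients rational. Allowing repetitions, we get
$$\frac1n\sum_{i=1}^n1_{\gamma_i^{-1}U}>1-\varepsilon\quad\text{on }Y_x.$$
Discarding the indices with $\gamma_i^{-1}U=\emptyset$ only increases this average, so we may assume $r(\gamma_i)\in V$. Choose bisections $B_i\ni\gamma_i$ with $r(B_i)\subseteq V$. The required inequality holds on an open set containing $Y_x$. Apply (P) and shrink the $B_i$. ∎

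The second lemma replaces amenability of stabilizers, which can fail for groupoids [KKLRU].

**Lemma 3.2.** *Let $y\in Y_x$, and let $C_1,\dots,C_n$ be bisections with $x\in s(C_i)$ and $C_iy=y$. Let $W\subseteq\bigcap_is(C_i)$ be an open neighbourhood of $x$, and let $\delta>0$. There is a nonempty finite set $F\subseteq r^{-1}(W)$, contained in one source fibre, with*
$$\sum_i|C_iF\,\triangle\,F|<\delta|F|.$$

*Proof.* This is the argument of Day and Namioka. Write $y=(x,m)$. The mean $m$ is a weak\* limit of finitely supported probability measures $\mu_j$ on $r^{-1}(W)$. Then $(C_{i*}\mu_j-\mu_j)_i\to0$ weakly in $\ell^1(\mathcal G)^n$. So some convex combination $\mu$ satisfies $\sum_i\|C_{i*}\mu-\mu\|_1<\delta$.

For $F_t=\{\beta:\mu(\beta)>t\}$ we have
$$\int_0^\infty|F_t|\,dt=1,\qquad\int_0^\infty|C_iF_t\triangle F_t|\,dt=\|C_{i*}\mu-\mu\|_1.$$
Hence some $F_t$ satisfies the inequality. Left multiplication preserves source fibres, so the intersection of $F_t$ with some source fibre also satisfies it. ∎

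Let $C_c(\mathcal G)$ act on the vector space with basis $\{\delta_y:y\in Y\}$ by
$$\Pi(b)\delta_y=\sum_{\gamma\in\mathcal G_{\pi(y)}}b(\gamma)\delta_{\gamma y}.$$
Its kernel $N$ is a two-sided ideal of $C_c(\mathcal G)$.

**Lemma 3.3.** *For every $\mathcal E$, every $b\in N$ and every $h\in C_0(X)$, we have $\|h-b\|_{\mathcal E}\ge\|h\|_\infty$. Hence the closure of $N$ in $F^{\mathcal E}_r(\mathcal G)$ has zero intersection with $C_0(X)$.*

*Proof.* Fix $x\in X$ and $y\in Y_x$. Write $b=\sum_jb_j$ with $b_j\in C_c(B_j)$ for bisections $B_j$. The terms with $x\notin s(B_j)$ vanish on $s^{-1}(W)$ for all small neighbourhoods $W$ of $x$, and we ignore them.

For the remaining terms put $c_j=b_j(B_jx)$, and let $c=\sum_j|c_j|$. Since $b\in N$, we have $\sum_jc_j\delta_{B_jy}=0$. Partition the indices according to the value of $B_jy$. The $c_j$ sum to zero over each class. Choose a representative of each class, and let $j'$ be the representative of the class of $j$. The bisection $C_j=B_{j'}^{-1}B_j$ fixes $y$.

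Given $\delta>0$, choose a small open $W\ni x$ inside $\bigcap_js(C_j)$ such that
$$|h(z)-h(x)|<\delta,\qquad\sum_j|b_j(B_jz)-c_j|<\delta\qquad(z\in W).$$
Take $F\subseteq\mathcal G_w\cap r^{-1}(W)$ from Lemma 3.2. Then $|B_jF\triangle B_{j'}F|=|C_jF\triangle F|$ and $\sum_jc_j1_{B_{j'}F}=0$. Therefore
$$\|\lambda_w(b)1_F\|_1\le\delta|F|+\Big\|\sum_jc_j\big(1_{B_jF}-1_{B_{j'}F}\big)\Big\|_1\le(1+c)\delta|F|.$$
Applying (2.1) to $\lambda_w(h-b)$ gives $\|h-b\|_{\mathcal E}\ge|h(x)|-(2+c)\delta$. Let $\delta\to0$. ∎

Call $Y$ *topologically free* if no bisection contained in $\mathcal G\setminus X$ fixes a nonempty open subset of $Y$ pointwise. This property will decide the alternative in Theorem B.

## 4. Constructing an annihilator

Suppose that an element fixes an open subset of $Y$. We will find conjugates of it such that all of them fix one given point, while every point nearby over $X$ is fixed by most of them. The common fixed point supplies a Følner set. The following lemma then supplies an annihilator.

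**Lemma 4.1.** *Let $K$ be a group and $g_1,\dots,g_n\in K\setminus\{1\}$. Suppose that some finite $F\subseteq K$ satisfies*
$$\sum_i|Fg_i\,\triangle\,F|<2^{-n}|F|.$$
*Let $\mathcal H$ be a conjugation-invariant family of subgroups of $K$, each of which contains $g_i$ for more than $3n/4$ indices $i$. Then there is a nonzero $a\in\mathbb ZK$ such that*
$$\sum_{k\in k_0H}a(k)=0\qquad(k_0\in K,\ H\in\mathcal H).\tag{4.1}$$

*Proof.* The equations have integer coefficients, so it suffices to find a nonzero finitely supported complex solution. Put $I(H)=\{i:g_i\in H\}$, and let $L_I=\langle g_i:i\in I\rangle$ for $I\subseteq\{1,\dots,n\}$.

*Case 1: $L_{I(H)}$ is infinite for every $H\in\mathcal H$.* We count equations, as in Tamari's proof of the Ore condition for amenable groups. Let
$$\partial F=\{k\in F:kg_i\notin F\text{ for some }i\}.$$
Then $|\partial F|<2^{-n}|F|$.

If $L_I$ is infinite, every left coset of $L_I$ that meets $F$ also meets $\partial F$. Otherwise its intersection with $F$ would be a nonempty finite set permuted by right multiplication by each $g_i$ with $i\in I$. That set would be the whole infinite coset.

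Now require a function $a$ supported in $F$ to sum to zero on every left coset of every infinite $L_I$. This imposes at most $2^n|\partial F|<|F|$ nontrivial homogeneous equations on $|F|$ unknowns, so there is a nonzero solution. Each left coset of $H$ is a disjoint union of left cosets of $L_{I(H)}$, so (4.1) holds.

*Case 2: $L=L_{I(H_0)}$ is finite for some $H_0\in\mathcal H$.* Let $\sigma$ be the permutation representation of $L$ on $\ell^2\big(\bigsqcup_{H\in\mathcal H}K/H\big)$, and put
$$t=\frac12\sum_{i\in I(H_0)}(g_i+g_i^{-1})\in\mathbb CL.$$
The $K$-stabilizer of each point $\omega$ belongs to $\mathcal H$. So among the indices $i\in I(H_0)$, fewer than $n/4$ satisfy $g_i\omega\ne\omega$, and more than $n/2$ satisfy $g_i\omega=\omega$. For every $g\in L$,
$$\operatorname{Re}\langle\sigma(g)\xi,\xi\rangle\ge\sum_{g\omega=\omega}|\xi(\omega)|^2-\sum_{g\omega\ne\omega}|\xi(\omega)|^2.$$
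Summing gives $\sigma(t)\ge n/4$.

If $\sigma$ were injective on the finite-dimensional C\*-algebra $\mathbb CL$, we would have $t\ge n/4$. But the canonical trace of $t$ is zero. So there is a nonzero $a\in\mathbb CL$ with $\sigma(a)=0$. The equations $\sigma(a)\delta_H=0$ are exactly (4.1). ∎

**Proposition 4.2.** *If $Y$ is not topologically free, then $N\ne0$. If moreover $\mathcal G=G$ is a group, then $N\cap\mathbb ZG\ne0$.*

*Proof.* Let $C\subseteq\mathcal G\setminus X$ be a bisection that fixes pointwise a nonempty open set $U\subseteq\pi^{-1}(s(C))$.

*Step 1: we may assume that $C$ consists of isotropy.* By Lemma 3.1, finitely many translates of $\pi(U)$ by bisections cover a nonempty open subset of $X$. Hence $\pi(U)$ is not nowhere dense. The open set
$$V=s(C)\cap\operatorname{int}\overline{\pi(U)}$$
is therefore nonempty, and $\pi(U)\cap V$ is dense in it. The identity $r(Cz)=z$ holds on $\pi(U)$, hence on $V$. Restrict $C$ to $V$, and replace $U$ by $U\cap\pi^{-1}(V)$.

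*Step 2: conjugates with a common fixed point.* Apply Lemma 3.1 with $\varepsilon=1/8$ to obtain $W$ and $B_1,\dots,B_m$. Each $C_i=B_i^{-1}CB_i$ is a bisection with source $W$ consisting of nonunit isotropy arrows. It fixes the open set $U_i=B_i^{-1}U$ pointwise.

Choose $y_0\in\pi^{-1}(W)$. Keep only the indices with $y_0\in U_i$, and renumber them $1,\dots,n$. Then $n>7m/8$. Every $y\in\pi^{-1}(W)$ lies outside $U_i$ for fewer than $m/8<n/4$ of these indices.

*Step 3: a Følner set in an isotropy group.* Lemma 3.2 at $y_0$ gives a finite $F\subseteq r^{-1}(W)$ with
$$\sum_{i=1}^n|C_iF\triangle F|<2^{-n}|F|.$$
The $C_i$ act as permutations of $r^{-1}(W)$. By splitting $F$ along the orbits of the group they generate, we may assume that $F$ lies in one orbit. This orbit has the form $K\beta$, where
$$z=r(\beta)\in W,\qquad g_i=C_iz,\qquad K=\langle g_1,\dots,g_n\rangle.$$
Here $K$ is a subgroup of the isotropy group at $z$, and no $g_i$ is the identity. The set $(F\beta^{-1})^{-1}\subseteq K$ satisfies the Følner hypothesis of Lemma 4.1.

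*Step 4: the annihilator.* For each $k\in K$, choose a product $A_k$ of the bisections $C_i^{\pm1}$ with $A_kz=k$. For $y\in Y_z$, let
$$H_y=\{k\in K:A_k\text{ fixes a neighbourhood of }y\text{ in }Y\text{ pointwise}\}.$$
Two bisections through $k$ agree over a neighbourhood of $z$. Hence $H_y$ does not depend on the choices, it is a subgroup, and $kH_yk^{-1}=H_{ky}$. Also $g_i\in H_y$ whenever $y\in U_i$. So Lemma 4.1 applies to $\mathcal H=\{H_y:y\in Y_z\}$ and gives a nonzero $a\in\mathbb ZK$.

If $kH_y=k'H_y$, then $A_k$ and $A_{k'}$ act identically near $y$. Since $a$ has finite support, (4.1) shows that
$$\sum_ka(k)\,\delta_{A_ky'}=0\tag{4.2}$$
for all $y'$ in a neighbourhood of $y$. This holds for each $y\in Y_z$. By (P), there is an open set $W'$ with $z\in W'\subseteq W$ such that (4.2) holds throughout $\pi^{-1}(W')$.

Choose $h\in C_c(W')$ with $h(z)=1$, and put
$$f=\sum_ka(k)\,(h\circ s)1_{A_k}\in C_c(\mathcal G).$$
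Then $\Pi(f)=0$ by (4.2), and $f|_{\mathcal G_z}=a\ne0$. For a group, $f=a$. ∎

## 5. Averaging, and the proof of Theorem B

The next lemma combines Powers' decomposition [Po] with Lemma 2.1.

**Lemma 5.1.** *Let $f\in C_c(\mathcal G)$, let $V\subseteq X$ be open, and let $U\subseteq\pi^{-1}(V)$ be nonempty and open. Suppose that no arrow $\gamma$ with $f(\gamma)\ne0$ carries a point of $U$ into $U$. For $k\ge2$, take $W,B_1,\dots,B_n$ from Lemma 3.1 with $\varepsilon=1/k$. Let $h\in C_c(W)$ satisfy $0\le h\le1$, and put*
$$v_i=(h\circ s)1_{B_i},\qquad\Phi(a)=\frac1n\sum_{i=1}^nv_i^*av_i.$$
*Then $\Phi$ is a contraction on $F^{\mathcal E}_r(\mathcal G)$, and $\|\Phi(f)\|_{\mathcal E}\le R_f\max_{E\in\mathcal E}\theta_k(E)$.*

*Proof.* The first assertion holds because $\|v_i\|,\|v_i^*\|\le1$.

Fix $x\in X$ and $y\in Y_x$. Let $P$ be multiplication by the indicator function of $\{\beta\in\mathcal G_x:\beta y\in U\}$. Write $T=\lambda_x(f)$ and $V_i=\lambda_x(v_i)$. The hypothesis gives $PTP=0$, so
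$$\lambda_x(\Phi(f))=\frac1n\sum_iV_i^tT(1-P)V_i+\frac1n\sum_iV_i^t(1-P)TPV_i.$$
Both terms have row and column sums at most $R_f$.

The column of $(1-P)V_i$ indexed by $\beta$ is zero unless $r(\beta)\in W$ and $B_i\beta y\notin U$. For each $\beta$, this happens for fewer than $n/k$ indices. Hence the first term has column sums at most $R_f/k$. By transposition, the second has row sums at most $R_f/k$. Apply Lemma 2.1(2). ∎

We also need the following observation.

**(F)** *If $Y$ is topologically free, $S\subseteq\mathcal G\setminus X$ is compact, and $V\subseteq X$ is nonempty and open, then there is a nonempty open $U\subseteq\pi^{-1}(V)$ with $SU\cap U=\emptyset$.*

To see this, write $S$ as a finite union of compact sets $S_j$ contained in bisections $C_j\subseteq\mathcal G\setminus X$. The fixed set of $C_j$ is relatively closed in an open subset of $Y$ and has empty interior, so it is nowhere dense. Choose $y\in\pi^{-1}(V)$ fixed by no $C_j$. For each $j$, either $\pi(y)\notin s(S_j)$ or $C_jy\ne y$. In both cases, $S_jU\cap U=\emptyset$ for all small neighbourhoods $U$ of $y$.

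**Proposition 5.2.** *If $Y$ is topologically free, then alternative (a) of Theorem B holds.*

*Proof.* Let $\mathcal E$ be admissible, and let $I$ be a nonzero closed ideal of $F^{\mathcal E}_r(\mathcal G)$. Some element of $I$ is nonzero at some arrow. Multiplying by a function supported in a bisection, we obtain $a\in I$ and $x_0\in X$ with $a(x_0)=1$.

Choose $f\in C_c(\mathcal G)$ with $\|a-f\|<1/8$. Since $X$ is open and closed, we can write $f=f_0+f_1$ with $f_0\in C_c(X)$ and $f_1\in C_c(\mathcal G\setminus X)$. The open set $V=\{x\in X:|f_0(x)-1|<1/8\}$ contains $x_0$.

Choose $U$ by (F) with $S=\operatorname{supp}f_1$. Apply Lemma 5.1 to $f_1$, with $k$ so large that $\|\Phi(f_1)\|\le1/8$, and with $h$ equal to $1$ on a nonempty open set. The function $\Phi(f_0)$ is supported in $W$, and
$$\Phi(f_0)(z)=h(z)^2\,\frac1n\sum_if_0(r(B_iz))\qquad(z\in W).$$
So $\|\Phi(f_0)-h^2\|\le1/8$. Therefore $\|\Phi(a)-h^2\|\le3/8$, while $\Phi(a)\in I$.

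Choose a nonzero $h_0\in C_c(X)$ with $h_0h=h_0$. In the quotient by $I$,
$$\|h_0+I\|=\|h_0(h^2-\Phi(a))+I\|\le\tfrac38\|h_0+I\|.$$
Thus $h_0\in I$. ∎

**Proof of Theorem B.** If $Y$ is topologically free, (a) holds by Proposition 5.2. Otherwise (b) holds by Proposition 4.2 and Lemma 3.3. Taking $\mathcal E=\{\ell^2\}$ shows that they cannot both hold.

It remains to show that, for admissible $\mathcal E$, the algebra is simple exactly when $\mathcal G$ is minimal and (a) holds. Clearly (b) excludes simplicity. If $O\subsetneq X$ is a nonempty open invariant set and $x\notin O$, then $\ker\lambda_x$ is a proper closed ideal containing $C_0(O)$. So minimality is also necessary.

Conversely, assume minimality and (a), and let $I$ be a nonzero closed ideal. Then $I\cap C_0(X)=C_0(O)$ for some nonempty open $O$. Conjugating by functions supported in bisections shows that $O$ is invariant. So $O=X$, and $I$ contains $C_c(\mathcal G)$. ∎

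## 6. Groups

Now let $\mathcal G=G$ be a group. Then $Y$ is a compact $G$-space. Each stabilizer $G_y$ is amenable, because it acts freely on $G$ and preserves a mean. The maps $\Phi$ of Lemma 5.1, with $h=1$, are averages of conjugations.

**Proof of Theorem A.** By Theorem B and its proof, each of (1), (2) and (3) is equivalent to topological freeness of $Y$.

Suppose that $Y$ is not topologically free. Proposition 4.2 gives a nonzero $a\in N\cap\mathbb ZG$, so (4) fails by Lemma 3.3. Divide $a$ by the greatest common divisor of its coefficients. Its image in $RG$ is then nonzero for every nonzero $R$. It annihilates $R[Gy]\cong R[G/G_y]$ for any $y\in Y$. So (5) fails for every $R$.

Suppose that $Y$ is topologically free. Then (4) follows from (1). For (5), let $H$ be amenable, and let $a\in RG$ be nonzero with support $S$. By (F), there is a nonempty open $U\subseteq Y$ with $tU\cap U=\emptyset$ for all $t\in S^{-1}S\setminus\{1\}$.

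Let $\nu$ be an $H$-invariant probability measure on $Y$. Integrating the conclusion of Lemma 3.1, with $\varepsilon=1/2$, gives $g\in G$ with $(g_*\nu)(U)>1/2$. Since $gHg^{-1}$ preserves $g_*\nu$, it meets $S^{-1}S$ only in $1$. The cosets $tgH$ for $t\in S$ are therefore distinct, and $a\delta_{gH}\ne0$. ∎

When $Y$ is topologically free, (F) and Lemma 5.1 also give the Powers property of [Ph]. So simplicity of $F^p_r(G)$ implies that property, which was left open in the introduction of [Ph].

**Proof of Theorem C.** Suppose first that $E$ has nontrivial Boyd indices. Then (1) follows from Theorem B.

Let $H\ne1$ be an amenable normal subgroup. Applying (2.1) to Følner sets of $H$ gives $|\sum_{g\in H}a(g)|\le\|a\|_E$ for $a\in\mathbb CG$. This defines a bounded unital trace different from the canonical trace $a\mapsto a(1)$.

If there is no such subgroup, $G$ acts faithfully on $Y$. For $g\ne1$, choose a nonempty open $U$ with $gU\cap U=\emptyset$. By Lemma 5.1, there are averages of conjugates of $g$ with arbitrarily small norm. So every bounded trace vanishes at $g$. This proves (2) for such $E$.

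Now suppose that the Boyd indices are not nontrivial. We show that the augmentation $\epsilon(a)=\sum_ga(g)$ is contractive. It then extends to a character, which rules out both simplicity and uniqueness of the trace.

*Case 1: $d_k^-=1$ for all $k$.* Let $a\in\mathbb CG$, and let $S$ be a finite symmetric set containing its support. Let $|\cdot|$ be word length on $\langle S\rangle$. Fix $m\ge1$, let $B$ be the ball of radius $m$, and put $k=|B|$. Define $\varphi(g)=\max(0,1-|g|/m)$ on $\langle S\rangle$, and $\varphi=0$ elsewhere. Then
$$|\lambda(t)\varphi-\varphi|\le m^{-1}1_B\qquad(t\in S).$$

Choose a nonzero finite sequence $\xi$ with $\|D_k\xi\|\le2\|\xi\|$. Since $G$ is infinite, there are elements $g_j$, one for each term of $\xi$, such that the sets $Bg_j$ are disjoint. Put $\zeta(g)=\sum_j\xi_j\varphi(gg_j^{-1})$. Then $\|\zeta\|\ge\|\xi\|$, and
$$\|\lambda(t)\zeta-\zeta\|\le\frac1m\|D_k\xi\|\le\frac2m\|\zeta\|\qquad(t\in S).$$
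Hence $|\epsilon(a)|\le\|a\|_E+\frac2m\sum_g|a(g)|$. Let $m\to\infty$.

*Case 2: $d_k^+=k$ for all $k$.* Let $E'$ be the dual symmetric norm on finitely supported sequences. Matrices with finitely supported rows and columns satisfy $\|T^t\|_{E'}=\|T\|_E$. The matrix $k^{-1}D_kD_k^t$ is doubly stochastic, so
$$d_k^-(E')\,\|D_k^t\eta\|_{E'}\le\|D_kD_k^t\eta\|_{E'}\le k\|\eta\|_{E'}.$$
Thus $k=d_k^+(E)\le k/d_k^-(E')$, and Case 1 applies to $E'$. With $\check a(g)=a(g^{-1})$, we get
$$|\epsilon(a)|=|\epsilon(\check a)|\le\|\check a\|_{E'}=\|a\|_E.\qquad∎$$

## 7. A non-Hausdorff counterexample

For a possibly non-Hausdorff étale groupoid, $\mathscr C_c(\mathcal G)$ is the span of the spaces $C_c(B)$ over all bisections $B$. The algebra $C^*_r(\mathcal G)$ is its completion in the norm $\sup_x\|\lambda_x(\cdot)\|$ on the spaces $\ell^2(\mathcal G_x)$. The *singular ideal* $J$ consists of the elements that vanish on a dense subset of $\mathcal G$; see [CEPSS, BGHL, Hu1]. If $\mathcal G$ is ample and $\Bbbk$ is a field, the *Steinberg algebra* $\Bbbk\mathcal G$ is the span of the indicator functions of compact open bisections.

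Our example comes from a self-similar action on an infinite alphabet, a framework used in [SS, MS].

### The alphabet

Let $\Gamma=\langle t_1,\dots,t_5\mid t_i^2=1\rangle$. For each reduced word $w=t_{i_m}\cdots t_{i_1}$, let $\Gamma$ act on $P_w=\{0,\dots,m\}$ as follows. The generator $t_i$ interchanges $j-1$ and $j$ whenever $i_j=i$, and fixes all other points. These are the actions used in the classical proof of residual finiteness.

Let $\Omega$ be the disjoint union of countably infinitely many copies of each $P_w$. It has two properties.

**(Ω1)** *Every point is moved by at most two of the five generators.*

**(Ω2)** *For every nonzero $a\in\Bbbk\Gamma$, infinitely many orbits contain points $\omega,\omega'$ with $\sum_{g\omega=\omega'}a(g)\ne0$.*

The first is clear. For the second, let $w$ have maximal length $m$ in the support of $a$. In any copy of $P_w$, the only element of length at most $m$ carrying $0$ to $m$ is $w$.

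### The groupoid

Let $X$ be the set of finite and infinite words over $\Omega$, including the empty word $\varnothing$. Give it the topology generated by the cylinders $\alpha X$, for finite words $\alpha$, and their complements. This is the usual compact, metrizable, totally disconnected unit space for the Cuntz algebra $\mathcal O_\infty$. Every nonempty open set contains a cylinder. Every neighbourhood of $\varnothing$ contains $\omega X$ for all but finitely many letters $\omega$.

Let $\Gamma$ act on the first letter: $g\varnothing=\varnothing$ and $g(\omega v)=(g\omega)v$. The homeomorphisms
$$\beta X\to\alpha X,\qquad\beta v\mapsto\alpha\,g(v),$$
together with the empty map, form a countable inverse semigroup. Let $\mathcal G$ be its groupoid of germs, in which two maps are identified at $x$ if they agree near $x$. It is second countable, ample and effective. It is minimal because every orbit meets every cylinder.

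Let $S_\alpha$ and $u_g$ be the indicator functions of the bisections given by $v\mapsto\alpha v$ and by $g$. Let $S_\alpha^*$ correspond to the inverse of the first map. For letters $\omega,\omega'$,
$$S_\omega^*S_{\omega'}=\delta_{\omega,\omega'}1,\qquad u_gS_\omega=S_{g\omega}.$$
The elements $S_\alpha u_gS_\beta^*$ span $\Bbbk\mathcal G$. Indeed, every compact open bisection is a finite disjoint union of restrictions of the basic bisections to compact open subsets of $X$. The indicator function of such a subset is an integer combination of the $S_\beta S_\beta^*$.

### Proof of Theorem D

*The Steinberg algebra is simple.* Write a nonzero $b\in\Bbbk\mathcal G$ as a finite sum
$$b=\sum_{(\alpha,\beta)}\sum_ga_{\alpha,\beta}(g)\,S_\alpha u_gS_\beta^*,$$
over distinct pairs $(\alpha,\beta)$, with every $a_{\alpha,\beta}\in\Bbbk\Gamma$ nonzero. Choose a pair $(\alpha_0,\beta_0)$ in the sum with $\beta_0$ of minimal length. Apply (Ω2) to $a_{\alpha_0,\beta_0}$, choosing $\omega,\omega'$ in an orbit that contains no letter of any $\alpha$ or $\beta$ in the sum.

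The product $S_\beta^*S_{\beta_0\omega}$ vanishes unless one of the two words is a prefix of the other. Since $\omega$ does not occur in $\beta$, minimality of the length of $\beta_0$ forces $\beta=\beta_0$. Hence
$$bS_{\beta_0\omega}=\sum_\alpha\sum_ga_{\alpha,\beta_0}(g)\,S_{\alpha(g\omega)}.$$
In each of the words $\alpha_0\omega'$ and $\alpha(g\omega)$, the last letter is the only letter from the chosen orbit. So one is a prefix of the other only if they are equal. Therefore
$$S_{\alpha_0\omega'}^*\,b\,S_{\beta_0\omega}=\Big(\sum_{g\omega=\omega'}a_{\alpha_0,\beta_0}(g)\Big)1,$$
which is a nonzero scalar. Thus $\Bbbk\mathcal G$ is simple.

*The reduced C\*-algebra is not simple.* Put $\Delta=\sum_{i=1}^5(1-u_{t_i})$. Each $t_i$ moves infinitely many letters, so its germ at $\varnothing$ is nontrivial. Hence
$$\|\Delta\|\ge\langle\lambda_\varnothing(\Delta)\delta_\varnothing,\delta_\varnothing\rangle=5.$$

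Let $x$ be an infinite word and $\gamma\in\mathcal G_x$. Then $r(\gamma)$ is an infinite word, with first letter $\omega$, say. If $t_i\omega=\omega$, then $t_i$ is the identity on $\omega X$, so $\lambda_x(u_{t_i})\delta_\gamma=\delta_\gamma$. By (Ω1), the symmetric matrix $\lambda_x(\Delta)$ has row and column sums at most $4$. So $\|\lambda_x(\Delta)\|\le4$.

The direct sum of the $\lambda_x$ over infinite words is therefore a unital representation of $C^*_r(\mathcal G)$ that is not isometric. Its kernel is a nonzero proper ideal. Elements of the kernel vanish on the dense set of arrows whose source is an infinite word, so $J\ne0$.

*The singular ideal has zero intersection with $\mathscr C_c(\mathcal G)$.* Since $\mathbb C\mathcal G$ is simple and $1\notin J$, we have $J\cap\mathbb C\mathcal G=0$.

Let $b\in\mathscr C_c(\mathcal G)$ satisfy $b(\gamma)\ne0$, and put $x=s(\gamma)$. Write $b=\sum_j(h_j\circ s)1_{B_j}$ with $h_j\in C(X)$ and compact open bisections $B_j$. The function $b'=\sum_jh_j(x)1_{B_j}$ takes finitely many values, and $b'(\gamma)\ne0$. Let $c>0$ be the least modulus of its nonzero values.

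Choose a compact open neighbourhood $O$ of $x$ such that $|b-b'|<c$ on $s^{-1}(O)$. The function $b'1_{s^{-1}(O)}$ is a nonzero element of $\mathbb C\mathcal G$, so it does not belong to $J$. It is therefore nonzero throughout some nonempty open set. The same is then true of $b$, so $b\notin J$. ∎

We do not know whether simplicity of $F^p_r(\mathcal G)$ can depend on $p\in(1,\infty)$ for non-Hausdorff or twisted groupoids.
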